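\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{thm-restate}
\usepackage[hypertexnames=false]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\pa}{\operatorname{par}}
\newcommand{\MM}{\operatorname{MM}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
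\newcommand{\mC}{\mathbf{C}}
\newcommand{\mD}{\mathbf{D}}
\newcommand{\mE}{\mathbf{E}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mJ}{\mathbf{J}}
\newcommand{\mL}{\mathbf{L}}
\newcommand{\mN}{\mathbf{N}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\mT}{\mathbf{T}}
\newcommand{\mU}{\mathbf{U}}
\newcommand{\mV}{\mathbf{V}}
\newcommand{\mY}{\mathbf{Y}}
\newcommand{\mZ}{\mathbf{Z}}
\newcommand{\mzero}{\mathbf{0}}
\newcommand{\mGa}{\mathbf{\Gamma}}
\newcommand{\mLa}{\mathbf{\Lambda}}
\newcommand{\mDe}{\mathbf{\Delta}}
\newcommand{\mXi}{\mathbf{\Xi}}

\begin{document}
\title{Fully Dynamic Maximum Matching and Matrix Rank in Sublinear Time on Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized data structure that maintains the exact size of a maximum matching in an $n$-vertex planar graph, under edge insertions and deletions, in $O(n^{0.821})$ worst-case time per update.
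To our knowledge, no bound polynomially below the $O(n)$ cost of an augmenting path search was known.
The graph need not be bipartite, and no embedding is used.
The same exponent holds for every proper minor-closed class, and more generally whenever all subgraphs have separators of square-root size.

The underlying result is a dynamic algorithm for the rank of a matrix, over any field, whose non-zero pattern is such a graph.
It carries the combination of separator trees, blocked updates and periodic restarts that Dong and Ye used for min-cost flow over to exact linear algebra, where Schur complements cannot be sparsified.

As a corollary, we obtain the same update time for reachability, strong connectivity and vertex-disjoint paths in minor-free directed graphs.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A central question about dynamic graphs is whether the size of a maximum matching can be maintained exactly in less time than it takes to read the graph.
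After an edge is inserted or deleted, one search for an augmenting path restores optimality in linear time.
For dense graphs, algebraic methods do better.
\cite{San07} reduced the problem to dynamic matrix rank and obtained $O(n^{1.495})$ update time, which \cite{BNS19} improved to $O(n^{1.407})$.
These bounds exceed $n$, so they give nothing on sparse graphs.
There, sublinear update times are known for $(1+\varepsilon)$-approximation~\cite{GP13,PS16}.

For static problems, the standard way to exploit sparsity is through separators.
We call a graph \emph{$\beta$-separable} if every subgraph on $j$ vertices has treewidth at most $\beta\sqrt j$.
We call an $n$-vertex graph \emph{separable} if this holds for a known $\beta\ge1$ with $\beta=n^{o(1)}$.
Planar graphs are separable, as are $K_h$-minor-free graphs, with $\beta=h^{3/2}$~\cite{AST90}.
So are graphs that can be drawn with $O(1)$ crossings per edge~\cite{DEW17}, which exclude no fixed minor.
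The \emph{graph of a matrix} $\mA\in\F^{n\times n}$ has an edge $uv$ whenever $u\ne v$ and $\mA_{u,v}$ or $\mA_{v,u}$ is non-zero.
Nested dissection~\cite{LRT79} eliminates a matrix along a recursive decomposition of this graph.
With it, \cite{MS06} found maximum matchings in planar graphs in $O(n^{\omega/2})$ time, where $\omega$ is the matrix multiplication exponent, and \cite{AY13} computed ranks of separable matrices over arbitrary fields.

Nested dissection has been made dynamic for Laplacians, whose Schur complements have sparse approximations.
\cite{GHP18} used this to maintain approximate effective resistances, and \cite{DGG22} used it inside an interior point method for planar min-cost flow.
Our starting point is the min-cost flow algorithm of Dong and Ye~\cite{DY23} for graphs of bounded treewidth.
Building on \cite{DGG22,GS22}, it treats the bottom of the separator tree as large blocks, and it restarts the whole data structure whenever the accumulated changes become more expensive than a new initialization.

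Rank is not preserved by approximation, so for matchings the Schur complements must be kept exactly.
The one at the top separator is a dense $\sqrt n\times\sqrt n$ matrix.
Updating it, or multiplying it by a single vector, takes $n$ operations.
\cite{DGL24} met the same obstacle for separable linear programs.
In this work, we use blocks and restarts to get around it.

\begin{restatable}[Main result]{theorem}{MainThm}\label{thm:main}
Let $\F$ be a fixed field, and let $\mA\in\F^{n\times n}$ undergo changes to single entries, such that its graph is separable at all times.
There is a randomized data structure that, after $O(n^{1.231})$ preprocessing time, reports $\rank\mA$ after each change in $O(n^{0.821})$ worst-case time.
Over any polynomially long sequence of changes, all answers are correct with high probability, even if the changes depend on earlier answers.
\end{restatable}

Time counts field operations and word operations.\footnote{If $\F$ has fewer than $n^c$ elements, for a large constant $c$, we pass to an extension of degree $O(\log n)$. This preserves ranks and costs a polylogarithmic factor. High probability means $1-n^{-c'}$ for any desired constant $c'$. We write $\Oh(\cdot)$ to hide $n^{o(1)}$ factors, and assume that $n$ is sufficiently large.}
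The exponent $0.821$ uses the recent bounds on matrix multiplication from~\cite{Ope26,Uzn26,ABZ26}.
Sublinearity does not depend on them, since we also obtain update time $\Oh(n^{(6-\omega)/(9-2\omega)})$, whose exponent is below $1$ for every $\omega<3$.

Our main application is the following.

\begin{restatable}[Dynamic matching]{corollary}{MatchCor}\label{cor:matching}
Let $G$ be an $n$-vertex graph that stays separable under edge insertions and deletions.
The size of a maximum matching of $G$ can be maintained with the guarantees of \cref{thm:main}.
The same holds for the maximum weight of a matching, if the edge weights are positive integers at most $W=n^{o(1)}$.
\end{restatable}

We know of no earlier $O(n^{1-\delta})$ update bound with $\delta>0$ for maximum matching in general planar graphs, even an amortized one.
As in \cite{San07,BNS19}, we maintain the optimal value and not an explicit matching.
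An explicit one cannot be maintained in sublinear time: on an even cycle, $O(1)$ updates can force every matched edge to change.

\begin{restatable}[Dynamic directed connectivity]{corollary}{ReachCor}\label{cor:reach}
Let $G$ be an $n$-vertex directed graph whose underlying graph stays separable under arc insertions and deletions.
With the guarantees of \cref{thm:main}, and $O(n^{0.821})$ time per operation, one can
\begin{enumerate}
\item maintain the maximum number of vertex-disjoint paths from a set $S_1$ to a set $S_2$, where an update may also add a vertex to either set or remove one;
\item answer whether a given vertex $u$ can reach a given vertex $v$;
\item maintain whether $G$ is strongly connected.
\end{enumerate}
\end{restatable}

For reachability in planar graphs, faster algorithms are known: near $n^{2/3}$ time per operation~\cite{Sub93}, and near $\sqrt n$ when the embedding is fixed~\cite{DS07}.
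These rely on the order of the vertices around a face.
For $K_h$-minor-free graphs, \cite{KZ25} gave a deletion-only reachability oracle with subquadratic total update time, using VC-dimension bounds that weaken as $h$ grows.
\cref{cor:reach} is fully dynamic, and its exponent does not depend on $h$.

\section{Overview}

We may take the matrix to be symmetric; call it $\mL$.
At a restart, we build a separator tree $\ct$ for its current graph.
Nested dissection along $\ct$ gives a matrix $\mT$, in factored form, such that $\mT\mL\mT^\top$ is block diagonal.
Neither $\ct$ nor $\mT$ changes during the next $O(K)$ updates.
In particular, a new edge is free to cross any separator.

There are two components.
\begin{enumerate}
\item A small dense matrix $\mN$, of order $O(K)$, records the effect of the updates on the rank (\cref{lem:small}).
Keeping changes in a small side matrix is the approach of \cite{San04}.
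His reduction from rank to matrix inverse~\cite{San07} uses dense random matrices, which would destroy the separators, so we work with the singular matrix directly.
The entries of $\mN$ come from products $e_v^\top\mT^\top\mGa\mT e_u$, where $u,v$ are indices touched by updates and $\mGa$ is block diagonal.

\item A data structure \textsc{Entries} supplies these products (\cref{thm:entries}).
The vector $\mT e_u$ is supported on the path from $u$ to the root of $\ct$, but computing it node by node costs $n$ operations near the root.
\end{enumerate}

As in \cite{DY23}, we therefore cut $\ct$ at a level where the regions are still large.
Each region there has about $s^2$ vertices and $s$ boundary vertices.
For each such region we precompute the linear map that sends a vector from its boundary all the way up the tree.
Similar tables appear in planar distance oracles~\cite{MS12}.
The vector $\mT e_u$ now costs $\Oh(s\sqrt n)$ time.

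Taking its product with all $K$ earlier vectors would cost $K\sqrt n$, which is too much.
So we also group the touched indices into blocks of size $s$, in the spirit of the two-level batching of~\cite{BNS19}.
A completed block is pushed back down the tree by fast matrix multiplication.
After that, a product with any of its members costs only $\Oh(s)$.

With square matrix multiplication, a restart takes $\Oh(n^{3/2}s^{\omega-3})$ time, and the cost per update is
\[
\Oh\big(n^{3/2}s^{\omega-3}/K+s\sqrt n+ns^{\omega-3}+K^2\big).
\]
For $\omega=9/4$, $s=n^{1/3}$ and $K=n^{5/12}$, this is $\Oh(n^{5/6})$.
Rectangular multiplication speeds up the restart and gives \cref{thm:main}.

\section{Rank between restarts}

We first express the rank of a modified matrix through a small one.
Let $\mL\in\F^{n\times n}$ be symmetric.
Suppose $\mT$ is invertible and, up to the order of the coordinates,
\[
\mT\mL\mT^\top=\mLa\oplus\mzero,
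\]
where $\mLa$ is non-singular of order $\rho=\rank\mL$.
Let $\mD$ be diagonal of order $n-\rho$, with independent uniform entries from a finite set $\Omega\subseteq\F$, and put
\begin{equation}\label{eq:gammas}
\mGa_1=\mLa^{-1}\oplus\mzero,\qquad \mGa_0=\mzero\oplus\mD.
\end{equation}

\begin{lemma}\label{lem:small}
Fix $\mE\in\F^{n\times q}$ and $\mDe\in\F^{q\times q}$, and define
\[
\mQ=\mE^\top\mT^\top\mGa_1\mT\mE,\qquad
\mP=\mE^\top\mT^\top\mGa_0\mT\mE,\qquad
\mN=\begin{bmatrix}\mzero&\mP\\ \mDe\mP&\mI+\mDe\mQ\end{bmatrix}.
\]
With probability at least $1-n/|\Omega|$,
\[
\rank(\mL+\mE\mDe\mE^\top)=\rho-q+\rank\mN .
\]
\end{lemma}

\begin{proof}
Split the rows of $\mY=\mT\mE$ into $\mY_1$, on the coordinates of $\mLa$, and $\mY_0$, on the others.
Then $\mQ=\mY_1^\top\mLa^{-1}\mY_1$ and $\mP=\mY_0^\top\mD\mY_0$.
Consider
\[
\begin{bmatrix}\mLa&\mzero&\mY_1\\ \mzero&\mzero&\mY_0\\ \mDe\mY_1^\top&\mDe\mY_0^\top&-\mI\end{bmatrix}.
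\]
Eliminating the block $-\mI$ leaves $\mT(\mL+\mE\mDe\mE^\top)\mT^\top$.
Eliminating $\mLa$ instead, and comparing ranks, gives
\begin{equation}\label{eq:two-ways}
q+\rank(\mL+\mE\mDe\mE^\top)=\rho+\rank\begin{bmatrix}\mzero&\mY_0\\ \mDe\mY_0^\top&-\mI-\mDe\mQ\end{bmatrix}.
\end{equation}

Let $\mY'$ consist of a maximal independent set of columns of $\mY_0$.
By the Cauchy--Binet formula,
\[
\det(\mY'^\top\mD\mY')=\sum_I\det(\mY'_I)^2\prod_{i\in I}\mD_{i,i},
\]
where $\mY'_I$ ranges over the maximal square submatrices of $\mY'$.
This is a non-zero polynomial of degree at most $n$ in the entries of $\mD$.
By the Schwartz--Zippel lemma, $\rank\mP=\rank\mY_0$ with probability at least $1-n/|\Omega|$.

In that event $\mP$ has the same row space as $\mY_0$, and the same column space as $\mY_0^\top$.
So in \eqref{eq:two-ways} we may replace $\mY_0$ by $\mP$, and then $\mDe\mY_0^\top$ by $\mDe\mP$, without changing the rank.
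Negating the second block column and the first block row yields $\mN$.
\end{proof}

The rank of $\mN$ is maintained by a standard method (cf.~\cite{FF09}), which we include for completeness.

\begin{lemma}\label{lem:dense}
Starting from the zero matrix, the rank of $\mN\in\F^{k\times k}$ can be maintained deterministically in $O(k^2)$ worst-case time per replacement of a row or a column.
\end{lemma}

\begin{proof}
We keep invertible $\mU,\mV$ with $\mU\mN\mV=\mJ=\mI_r\oplus\mzero$.
A replacement turns this product into $\mJ+ab^\top$, where $a,b$ take $O(k^2)$ time to compute.
Suppose $a\ne0$, and let $i$ be the last index with $a_i\ne0$.
Let $\mR$ be the row operations that subtract multiples of row $i$ from earlier rows so that $\mR a=a_ie_i$.
If $i>r$, then $\mR\mJ=\mJ$.
If $i\le r$, then $\mR\mJ\mR^{-1}=\mJ$, and we also apply $\mR^{-1}$ on the right.

The product now agrees with $\mJ$ outside row $i$.
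Use the other non-zero rows to clear their columns in row $i$.
If row $i$ is still non-zero, reduce it to a unit vector by column operations.
Finally, permute rows and columns.
In total we apply $O(k)$ elementary operations to $\mU$ and $\mV$, at $O(k)$ time each.
\end{proof}

\section{Nested dissection on separable graphs}

This section constructs $\mT$ for any symmetric matrix with a separable graph.
We do not assume that any principal minor is non-zero.

\subsection{Separator tree for separable graphs}

Our tree is a variant of those in \cite{DGG22,DY23,DGL24}, with logarithmic branching.

\begin{definition}[Separator tree]\label{def:tree}
A \emph{separator tree} of $G=(V,E)$ is a rooted tree $\ct$.
Each node $H$ has an \emph{interior} $X_H\subseteq V$, a \emph{boundary} $\partial H\subseteq V\setminus X_H$, and a set $F_H\subseteq X_H$, such that:
\begin{enumerate}
\item The root has $X_H=V$ and $\partial H=\emptyset$.
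\item $X_H$ is the disjoint union of $F_H$ and the interiors of the children of $H$. Each child $H'$ has $\partial H'\subseteq F_H\cup\partial H$.
\item Every neighbour of a vertex of $X_H$ lies in $X_H\cup\partial H$.
\end{enumerate}
The \emph{level} of a node is its distance from the root, and $\pa(H)$ is the parent of $H$.
\end{definition}

The sets $F_H$ partition $V$.
We write $h(u)$ for the node with $u\in F_{h(u)}$, and $\cp(u)$ for the path from $h(u)$ to the root.
By induction, every $v\in\partial H$ has $h(v)$ a proper ancestor of $H$.
This has two consequences.
\begin{itemize}
\item[(a)] If $H'$ is outside the subtree of $H$, then $F_{H'}\cup\partial H'$ is disjoint from $X_H$.
If neither node is an ancestor of the other, then $X_{H'}$ is disjoint from $X_H$ as well.
\item[(b)] Both ends of an edge $uv$ lie in $F_H\cup\partial H$, where $H$ is the deeper of $h(u)$ and $h(v)$.
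\end{itemize}
From now on, let $d=\lceil\log_2 n\rceil$ and $m_\ell=n/d^\ell$.

\begin{theorem}\label{thm:tree}
Given a separable graph on $n$ vertices, we can construct, with high probability and in $\Oh(n)$ time, a separator tree with $O(\log n)$ levels and at most $5d$ children per node.
Each level $\ell$ has $m_\ell\ge1$ and contains $\Oh(n/m_\ell)$ nodes, and each of these satisfies $|F_H\cup\partial H|=\Oh(\sqrt{m_\ell})$.
\end{theorem}

We find the separators with the following result.

\begin{lemma}[\cite{BGS21}]\label{lem:bgs}
Given a graph $G$ with $n$ vertices and $m$ edges, a tree decomposition of width $O(\tw(G)\log^3n)$ can be computed with high probability in $(n+m)^{1+o(1)}$ time.
\end{lemma}

On a small subgraph we repeat this algorithm $O(\log n)$ times and keep the narrowest valid output, so that the failure probability is inverse polynomial in the original $n$.

\begin{proof}[Proof of \cref{thm:tree}]
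Let $\lambda=2c_0\beta d^{3/2}\log^3n$, for a large constant $c_0$.
We maintain the invariant that nodes at level $\ell$ satisfy $|X_H|\le m_\ell$ and $|\partial H|\le\lambda\sqrt{m_\ell}$.
If $m_\ell<\lambda^2$, we make $H$ a leaf with $F_H=X_H$.

Otherwise, $G_H=G[X_H\cup\partial H]$ has at most $2m_\ell$ vertices.
Give weight $1/m_\ell$ to each interior vertex and weight $1/(\lambda\sqrt{m_\ell})$ to each boundary vertex, for a total of at most $2$.
Compute a tree decomposition of $G_H$ by \cref{lem:bgs}, root it, and place the weight of each vertex at its topmost bag.
Going bottom-up, select a bag whenever its remaining subtree has weight more than $1/d$, and detach that subtree.
At most $2d$ bags are selected.
Their union $S$ satisfies
\[
|S|\le c_0\beta d\sqrt{m_\ell}\log^3n=\tfrac{\lambda}{2}\sqrt{m_{\ell+1}},
\]
and every component of $G_H-S$ has weight at most $1/d$.

Merge the components into groups for as long as two groups have total weight at most $1/d$.
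In the end at most one group has weight at most $1/(2d)$, so there are at most $5d$ groups.
Set $F_H=S\cap X_H$.
For each group $Y$, create a child $H'$ with
\[
X_{H'}=Y\cap X_H,\qquad \partial H'=(Y\cap\partial H)\cup S.
\]
The conditions of \cref{def:tree} hold.
Moreover $|X_{H'}|\le m_{\ell+1}$, and since $d\ge4$,
\[
|\partial H'|\le\frac{\lambda\sqrt{m_\ell}}{d}+|S|\le\Big(\frac1{\sqrt d}+\frac12\Big)\lambda\sqrt{m_{\ell+1}}\le\lambda\sqrt{m_{\ell+1}} .
\]

Only nodes with $m_\ell\ge\lambda^2\ge d$ are split, so every level has $m_\ell\ge1$ and $\ell\le\log n/\log d$.
Level $\ell$ has at most $(5d)^\ell=5^\ell n/m_\ell$ nodes, and $5^\ell=n^{o(1)}$.
Since $\lambda=n^{o(1)}$, the size bounds follow.

For the running time, we first note that a subgraph on $j$ vertices has $j\cdot n^{o(1)}$ edges.
Indeed, the construction above, with the same $d$ and $\lambda$, shows that it has a separator tree with $\sum_H|F_H\cup\partial H|^2\le j\cdot n^{o(1)}$, and (b) applies.
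Hence processing $H$ and extracting the graphs of its children from $G_H$ takes $\Oh(m_\ell)$ time.
This is $\Oh(n)$ per level.
\end{proof}

\subsection{Elimination with delayed pivots}

A coordinate that cannot be eliminated at its own node is passed to the parent.
This is the delayed pivoting of multifrontal methods~\cite{DR83}; see \cite{FHT20} for a version on tree decompositions.
The next lemma limits the number of delayed coordinates.

\begin{lemma}\label{lem:local}
Let $\mZ$ be a symmetric matrix on an index set $\Phi\sqcup\partial$ of size $k$.
In $k^{\omega+o(1)}$ time we can find a partition $\Phi=J^1\sqcup J^0\sqcup D$ with $|D|\le|\partial|$, and an invertible $\mT$ with $\mT e_b=e_b$ for all $b\in\partial$, such that
\[
\mT\mZ\mT^\top=\mLa\oplus\mzero\oplus\mZ'.
\]
The three blocks are indexed by $J^1$, $J^0$ and $D\cup\partial$, and $\mLa$ is non-singular.
\end{lemma}

\begin{proof}
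Let $\mathcal K\subseteq\F^\Phi$ be the kernel of $\mZ_{\Phi,\Phi}$, and let $\mathcal K_0=\{y\in\mathcal K:y^\top\mZ_{\Phi,\partial}=0\}$.
Then $\dim\mathcal K-\dim\mathcal K_0\le|\partial|$.
Form an invertible matrix on $\Phi$ from three groups of rows: a basis of a complement of $\mathcal K$, a basis of $\mathcal K_0$, and a basis of a complement of $\mathcal K_0$ in $\mathcal K$.
Let $J^1$, $J^0$ and $D$ index these groups.
Extend the matrix by the identity on $\partial$ and apply it to both sides of $\mZ$.

The rows in $J^0$ become zero, and the rows in $D$ vanish on $\Phi$.
The $J^1\times J^1$ block is non-singular, because a symmetric form is non-degenerate on any complement of its kernel.
Clear the $\partial\times J^1$ block by subtracting combinations of rows in $J^1$ from rows in $\partial$, and do the same for the columns.
Both transformations fix $e_b$ for $b\in\partial$.
All steps are dense Gaussian eliminations, which take matrix multiplication time~\cite{IMH82}.
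\end{proof}

Now let $\mL$ be symmetric, and let $\ct$ be the tree of \cref{thm:tree} for its graph.
By (b), we can write $\mL=\sum_H\mL_H$ with each $\mL_H$ symmetric and supported on $F_H\cup\partial H$.
We pad vectors and matrices with zeros as needed, except that transformations are extended by the identity.

Process the nodes from the deepest level to the root.
At $H$, with $H'$ ranging over its children, put
\[
\Phi_H=F_H\cup\bigcup_{H'}D_{H'},\qquad W_H=\Phi_H\cup\partial H,\qquad \mZ_H=\mL_H+\sum_{H'}\mZ'_{H'} .
\]
Then $\Phi_H\subseteq X_H$, and $\mZ_H$ is supported on $W_H$.
Apply \cref{lem:local} to $\mZ_H$ with the sets $\Phi_H$ and $\partial H$.
Call its outputs $J_H^1,J_H^0,D_H,\mT_H,\mLa_H,\mZ'_H$, and put $J_H=J^1_H\cup J^0_H$.
Let $\mT$ be the product of all the $\mT_H$, with earlier ones on the right.
We store only the factors.

Let $\mB_H$ be the rows of $\mT_H$ indexed by $J_H$, viewed as a map $\F^{W_H}\to\F^{J_H}$.
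Let $\mC_H$ be the rows indexed by $D_H\cup\partial H$, viewed as a map $\F^{W_H}\to\F^{W_{\pa(H)}}$.
For $u\in V$ and $H\in\cp(u)$, define $x_{u,H}\in\F^{W_H}$ by
\begin{equation}\label{eq:carry}
x_{u,h(u)}=e_u,\qquad x_{u,\pa(H)}=\mC_Hx_{u,H}.
\end{equation}

\begin{theorem}[Factorization]\label{thm:factor}
The procedure above takes $\Oh(n^{\omega/2})$ time, and $|W_H|=\Oh(\sqrt{m_\ell})$ for $H$ at level $\ell$.
The sets $J_H$ partition $V$, and:
\begin{enumerate}
\item $\mT\mL\mT^\top=\sum_H\mLa_H$, where $\mLa_H$ is a non-singular block on $J_H^1$.
\item $\mT e_u=\sum_{H\in\cp(u)}\mB_Hx_{u,H}$ for every $u\in V$.
\end{enumerate}
\end{theorem}

\begin{proof}
The size bound follows from \cref{thm:tree} and $|D_{H'}|\le|\partial H'|$.
Level $\ell$ therefore costs $\Oh((n/m_\ell)\,m_\ell^{\omega/2})=\Oh(n^{\omega/2})$.
A coordinate $u$ enters $\Phi_H$ at $H=h(u)$, and moves up the tree until it is placed in some $J_H$.
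The root has an empty boundary and delays nothing.
So the sets $J_H$ partition $V$.

For the first item, we claim that at each moment the transformed matrix is the sum of
\begin{itemize}
\item $\mLa_{H'}$ over the processed nodes $H'$,
\item $\mZ'_{H'}$ over the processed nodes whose parent is unprocessed, and
\item $\mL_{H'}$ over the unprocessed nodes.
\end{itemize}
This holds initially.
When we reach $H$, some of these terms add up to $\mZ_H$.
All the others have zero rows and columns on $\Phi_H$.
For $\mLa_{H'}$ with $H'$ a descendant of $H$, this is because $J_{H'}$ is never passed upward; for the remaining terms it is (a).
As $\mT_He_j=e_j$ for every $j\notin\Phi_H$, the other terms are unchanged by $\mT_H$, while $\mZ_H$ becomes $\mLa_H+\mZ'_H$.
This proves the claim, and the first item is its final case.

For the second item, apply the factors to $e_u$ one level at a time.
Nodes deeper than $h(u)$ do not have $u$ in their interiors, so they act trivially.
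Suppose that on reaching the level of $H\in\cp(u)$, the vector equals $x_{u,H}$ plus the terms $\mB_{H'}x_{u,H'}$ for $H'\in\cp(u)$ below $H$.
The factor $\mT_H$ fixes the latter terms, and sends $x_{u,H}$ to $\mB_Hx_{u,H}+\mC_Hx_{u,H}$.
Both before and after this step, the vector is supported on $X_H\cup\partial H$.
By (a), the other nodes of this level act trivially on it.
The item follows by induction.
\end{proof}

\section{Entry maintenance}

Fix the factorization of \cref{thm:factor}.
Let $\mGa=\sum_H\mGa_H$, where $\mGa_H$ is a symmetric matrix on $J_H$, and define
\[
\langle u,v\rangle=e_u^\top\mT^\top\mGa\mT e_v .
\]
Both matrices in \eqref{eq:gammas} have this form.
Write $\MM(s)$ for the time to multiply a $\lceil\sqrt n\rceil\times s$ matrix by an $s\times s$ matrix.

\begin{theorem}\label{thm:entries}
For every integer $1\le s\le\sqrt n$, there is a deterministic data structure \textsc{Entries} with the following procedures:
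\begin{itemize}
\item $\textsc{Initialize}(\mGa,s)$: Preprocess in $\Oh\big(n^{\omega/2}+(n/s^2)\MM(s)\big)$ time.
\item $\textsc{Touch}(u)$: Return $\langle u,u\rangle$, and $\langle u,v\rangle$ for every previously touched $v$.
Over $O(\sqrt n)$ calls, each call takes $\Oh(s\sqrt n+ns^{\omega-3})$ worst-case time.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\mXi_H=\mB_H^\top\mGa_H\mB_H$.
Let $w_{v,H}=\mXi_Hx_{v,H}$ for $H\in\cp(v)$, and $w_{v,H}=0$ otherwise.
By the second item of \cref{thm:factor},
\begin{equation}\label{eq:path}
\langle u,v\rangle=\sum_{H\in\cp(u)}x_{u,H}^\top w_{v,H}.
\end{equation}
Call a node at level $\ell$ \emph{upper} if $m_\ell\ge s^2$.
Let $R(u)$ be the deepest upper node on $\cp(u)$.
If $R(u)\ne h(u)$, then $R(u)$ has a child that is not upper, so its level has $m_\ell<ds^2$.
In that case $|W_H|=\Oh(s)$ for $R(u)$ and for all nodes below it.
If $R(u)=h(u)$, then $x_{u,R(u)}=e_u$.
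Either way, $x_{u,R(u)}$ has $\Oh(s)$ non-zero entries.

\emph{Initialization.}
We compute all $\mXi_H$ in $\Oh(n^{\omega/2})$ time.
For each upper node $H$, and each $H'$ equal to $H$ or an ancestor of it, define
\[
\mC_{H'\to H'}=\mI,\qquad \mC_{H\to H'}=\mC_{\pa(H)\to H'}\,\mC_H\quad(H\ne H').
\]
We store both $\mC_{H\to H'}$ and $\mXi_{H'}\mC_{H\to H'}$.
For $H\ne H'$, each is obtained from the corresponding matrix of $\pa(H)$ by multiplying with $\mC_H$ on the right.
At level $\ell$, this is a product of an $\Oh(\sqrt n)\times\Oh(\sqrt{m_\ell})$ matrix with an $\Oh(\sqrt{m_\ell})\times\Oh(\sqrt{m_\ell})$ matrix.
Since $m_\ell\ge s^2$, splitting it into blocks gives cost $\Oh((m_\ell/s^2)\MM(s))$.
There are $\Oh(n/m_\ell)$ nodes on the level, each with $O(\log n)$ ancestors, so the initialization bound follows.

\emph{Lifting an index.}
On $\textsc{Touch}(u)$, we compute and store $x_{u,H}$ and $w_{u,H}$ for all $H\in\cp(u)$.
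The vectors at nodes below $R=R(u)$, together with $x_{u,R}$, follow from \eqref{eq:carry} in $\Oh(s^2)$ time.
For $H=R$ and its ancestors, we use
\[
x_{u,H}=\mC_{R\to H}\,x_{u,R},\qquad w_{u,H}=(\mXi_H\mC_{R\to H})\,x_{u,R}.
\]
Each product reads $\Oh(s)$ columns of length $\Oh(\sqrt n)$.
So lifting takes $\Oh(s\sqrt n)$ time.

\emph{Sealing a block.}
Divide the touched indices, in order of arrival, into blocks of size $s$.
Once a block is complete, we compute the following vector for each of its members $v$ and each upper node $H$:
\[
z_{v,H}=\sum_{H'}\mC_{H\to H'}^\top w_{v,H'},
\]
where $H'$ ranges over $H$ and its ancestors.
At the root $z_{v,H}=w_{v,H}$, and elsewhere
\[
z_{v,H}=w_{v,H}+\mC_H^\top z_{v,\pa(H)}.
\]
We evaluate this recurrence top-down, for all $s$ members at once.
A node at level $\ell$ needs one product of a square matrix of order $\Oh(\sqrt{m_\ell})$ with a matrix of $s$ columns, which costs $\Oh((m_\ell/s^2)s^\omega)$.
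The whole block thus costs $\Oh(ns^{\omega-2})$.
We spread this work evenly over the next $s$ calls, at $\Oh(ns^{\omega-3})$ per call, and then call the block \emph{sealed}.

\emph{Answering.}
At any time at most $2s$ touched indices $v$ are not in a sealed block.
For each of them, and for $v=u$, we evaluate \eqref{eq:path} directly in $\Oh(\sqrt n)$ time.
For $v$ in a sealed block, we collect the terms of \eqref{eq:path} at and above $R=R(u)$ to get
\[
\langle u,v\rangle=x_{u,R}^\top z_{v,R}+\sum_{H\in\cp(u)\text{ below }R}x_{u,H}^\top w_{v,H}.
\]
This takes $\Oh(s)$ time, and there are $O(\sqrt n)$ such indices.
Both groups cost $\Oh(s\sqrt n)$ in total.
\end{proof}

\section{Proof of main theorems}

We need one result on matrix multiplication.
Its square case $\omega\le9/4$ is due to \cite{Ope26} and the rectangular extension to \cite{Uzn26}; we use the version for all fields.

\begin{lemma}[\cite{ABZ26}]\label{lem:mm}
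Over every field, and for every fixed $\kappa\ge1$, an $s^\kappa\times s$ matrix can be multiplied by an $s\times s$ matrix in $s^{1+\kappa+1/(4\kappa)+o(1)}$ operations.
\end{lemma}

The \emph{$b$-fold blow-up} of a graph replaces each vertex by a clique on $b$ copies, and joins all copies of adjacent vertices.
The blow-up of a $\beta$-separable graph is $2b\beta$-separable.
Indeed, a subgraph on $j$ vertices uses copies of at most $j$ original vertices, and replacing those by their copies in every bag gives bags of size at most $b(\beta\sqrt j+1)$.
So blow-ups with $b=n^{o(1)}$ preserve separability.

\begin{algorithm}
\caption{One instance of the rank data structure, for a symmetric matrix $\mL$}\label{alg:rank}
\begin{algorithmic}[1]
\Procedure{Restart}{$\mL,s$}
\State Build $\ct$ and the factors of $\mT$ \Comment{\cref{thm:tree,thm:factor}}
\State $\rho\gets\sum_H|J_H^1|$; sample $\mD$ and form $\mGa_1,\mGa_0$ as in \eqref{eq:gammas}
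\State Initialize one copy of \textsc{Entries} for $\mGa_1$ and one for $\mGa_0$ \Comment{\cref{thm:entries}}
\State $U\gets\emptyset$; let $\mQ,\mP,\mDe,\mN$ be empty
\EndProcedure
\Statex
\Procedure{Update}{$u,v,\delta$} \Comment{add $\delta$ to $\mL_{u,v}$ and $\mL_{v,u}$, where $u\ne v$}
\For{$y\in\{u,v\}\setminus U$}
\State Add $y$ to $U$, and extend $\mDe$ by a zero row and column
\State Call $\textsc{Touch}(y)$ on both copies, and extend $\mQ$ and $\mP$ by the results
\State Add the two new rows and two new columns of $\mN$
\EndFor
\State Add $\delta$ to $\mDe_{u,v}$ and $\mDe_{v,u}$, and replace the two affected rows of $\mN$
\State \Return $\rho-|U|+\rank\mN$ \Comment{\cref{lem:small,lem:dense}}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\MainThm*

\begin{proof}
We maintain the rank of
\[
\mL=\begin{bmatrix}\mzero&\mA\\ \mA^\top&\mzero\end{bmatrix},
\]
which is twice that of $\mA$.
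Its graph lies in the $2$-fold blow-up of the graph of $\mA$, so it is separable.
A change to $\mA$ is one call to \textsc{Update} in \cref{alg:rank}.
We keep writing $n$ for the order of the matrix.
Let $s,K\le\sqrt n$ be parameters.

\emph{One instance.}
An instance receives at most $3K$ updates after its restart, so $|U|\le6K$.
Let $\mE$ have columns $e_u$ for $u\in U$, and let $\mL_0$ be the matrix at the restart.
The current matrix is $\mL_0+\mE\mDe\mE^\top$, and $\mQ,\mP,\mN$ are the matrices of \cref{lem:small}.

When an index joins $U$, the new row and column of $\mDe$ are zero.
Hence the old entries of $\mN$ do not change, and the new ones take $O(K^2)$ time to compute.
Changing two entries of $\mDe$ changes two rows of $\mN$.
We pad $\mN$ with zeros to order $12K$ and maintain its rank by \cref{lem:dense}.
By \cref{thm:tree,thm:factor,thm:entries}, the restart and the updates take time
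\[
t_{\rm restart}=\Oh\big(n^{\omega/2}+(n/s^2)\MM(s)\big),\qquad
t_{\rm update}=\Oh\big(s\sqrt n+ns^{\omega-3}+K^2\big).
\]

\emph{Restarts in the worst case.}
Instance $0$ is built during preprocessing and answers updates $1,\dots,3K$.
For $j\ge1$, instance $j$ starts from the matrix after update $jK$.
It performs \textsc{Restart} in equal portions during the next $K$ updates.
During the following $K$ updates, it processes logged updates two at a time, and so catches up at update $(j+2)K$.
It then answers updates $(j+2)K+1,\dots,(j+3)K$.

At most three instances are active at once.
Each of the three slots keeps a private copy of the matrix, which it brings up to date from the log as part of its restart.
The worst-case time per update is therefore $O(t_{\rm restart}/K+t_{\rm update})$.
If the construction of a separator tree fails or exceeds its time bound, we stop it and count this as an error.

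\emph{Correctness.}
For a fixed sequence of changes, $\mT$, $\mE$ and $\mDe$ are independent of $\mD$.
Take $|\Omega|\ge n^c$ for a large constant $c$.
By \cref{thm:tree}, \cref{lem:small} and a union bound, all answers are correct with high probability.
Now consider an adaptive adversary, and fix its random choices.
The changes it makes when every answer is correct form a fixed sequence.
The actual execution follows this sequence up to the first error, so the same bound applies.

\emph{Parameters.}
Let $\sigma=(5-\sqrt{19})/2=0.32055\ldots$, a root of $\sigma^2-5\sigma+3/2$.
Choose $s=\lceil n^\sigma\rceil$ and $K=\lceil n^{1/4+\sigma/2}\rceil$.
\cref{lem:mm} with $\kappa=1/(2\sigma)$ gives $\MM(s)=\Oh(n^{1/2+\sigma+\sigma^2/2})$.
Using also $\omega\le9/4$, we get
\[
t_{\rm restart}=\Oh\big(n^{3/2-\sigma+\sigma^2/2}\big)=\Oh\big(n^{3/4+3\sigma/2}\big)=O(n^{1.231}).
\]
Each of $t_{\rm restart}/K$, $s\sqrt n$ and $K^2$ is $\Oh(n^{1/2+\sigma})$, and $ns^{\omega-3}=O(n^{0.76})$.
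The time per update is $\Oh(n^{1/2+\sigma})=O(n^{0.821})$.
\end{proof}

\begin{remark}
Square multiplication alone gives $\MM(s)=\Oh(\sqrt n\,s^{\omega-1})$, and so $t_{\rm restart}=\Oh(n^{3/2}s^{\omega-3})$.
Take $\sigma=3/(18-4\omega)$, with $s$ and $K$ defined from $\sigma$ as above.
Then $t_{\rm restart}/K=\Oh(n^{1/2+\sigma})$, and $1-(3-\omega)\sigma\le1/2+\sigma$ because $\omega\le3$.
The update time is $\Oh(n^{(6-\omega)/(9-2\omega)})$.
\end{remark}

For the graph problems we work over a field of characteristic $2$ with $n^{\Theta(1)}$ elements, so that field operations take polylogarithmic time.
In each case the answer is determined by the rank of a matrix with one indeterminate $\xi_e$ per edge.
We substitute a fresh random field element for $\xi_e$ whenever $e$ is inserted.
By the Schwartz--Zippel lemma, this preserves the rank with high probability.
The outputs depend only on the graph until the first error, so adaptivity is handled as above.

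\MatchCor*

For weights we use a classical fact from realization theory: the two standard descriptions of the McMillan degree agree.

\begin{lemma}[{see \cite[Chapter 6]{Kai80}}]\label{lem:mcmillan}
Let $\mA(t)=\sum_{j=1}^W\mA_jt^j$ be a polynomial matrix over a field, and put $\mA_j=\mzero$ for $j>W$.
The rank of the block Hankel matrix $(\mA_{i+j-1})_{i,j\in[W]}$ equals the maximum degree of a minor of $\mA(t)$, where the empty minor is $1$.
\end{lemma}

\begin{proof}[Proof of \cref{cor:matching}]
In characteristic $2$, the Tutte matrix has $\mA_{u,v}=\mA_{v,u}=\xi_{uv}$ for each edge $uv$, and zeros elsewhere.
Its rank is twice the size of a maximum matching~\cite{Lov79}.
Its graph is $G$, and an edge update changes two entries.
So \cref{thm:main} gives the unweighted claim.

With weights $c_{uv}$, set $\mA(t)_{u,v}=\mA(t)_{v,u}=\xi_{uv}t^{c_{uv}}$.
Let $\nu$ be the maximum weight of a matching.
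We show that the maximum degree in $t$ of a minor is $2\nu$.

The principal minor on the vertices of an optimal matching is the square of a Pfaffian.
The terms of this Pfaffian are distinct monomials in $\xi$, one for each perfect matching of these vertices.
Hence this minor has degree $2\nu$.

Conversely, each term of an arbitrary minor corresponds to a set of vertex-disjoint directed paths and cycles in $G$.
Among the terms that contain an odd cycle, reversing the odd cycle with the smallest vertex is an involution without fixed points.
It preserves the monomial, so these terms cancel.
In every other term, the edges split, with multiplicity, into two matchings.
Such a term has degree at most $2\nu$.

By \cref{lem:mcmillan}, applied over the field of rational functions in $\xi$, the block Hankel matrix has rank $2\nu$.
(For bipartite graphs, its pattern corresponds to the unfolded graph of~\cite{KLST01}.)
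It has order $nW$, its graph lies in the $W$-fold blow-up of $G$, and an edge update changes at most $2W$ of its entries.
The exponents in the proof of \cref{thm:main} are strictly smaller than $1.231$ and $0.821$, so the extra $n^{o(1)}$ factors are absorbed.
\end{proof}

\ReachCor*

\begin{proof}
We use the usual reduction to matching.
For each vertex $v$, create vertices $v^-,v^+,a_v,b_v$ and the edge $v^-v^+$.
Add the edge $u^+v^-$ for each arc $(u,v)$, the edge $a_vv^-$ for each $v\in S_1$, and the edge $v^+b_v$ for each $v\in S_2$.
This graph lies in the $4$-fold blow-up of the underlying graph of $G$, and each update changes one of its edges.

The edges $v^-v^+$ form a matching of size $n$.
Its augmenting paths correspond exactly to the directed paths from $S_1$ to $S_2$ in $G$, and the correspondence preserves vertex-disjointness.
The size of a maximum matching is $n$ plus the maximum number of vertex-disjoint augmenting paths.
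So the first item follows from \cref{cor:matching}.

For the second item, keep another copy with $S_1=S_2=\emptyset$.
To answer a query, add $u$ to $S_1$ and $v$ to $S_2$, read off the number of paths, and undo both changes.

For the third item, fix a vertex $r$.
Take the directed Laplacian of $G$ with arc weights $\xi_e$, and delete the row and column of $r$.
By the directed matrix-tree theorem~\cite{Tut48}, its determinant is a sum of distinct monomials, one for each spanning arborescence directed away from $r$.
The matrix thus has full rank exactly when $r$ reaches every vertex.
An arc update changes at most two entries.
We apply \cref{thm:main} to this matrix and to the one for the reversed graph; $G$ is strongly connected if and only if both have full rank.
\end{proof}

\begin{thebibliography}{DGG$^+$22}

\bibitem[ABZ26]{ABZ26}
A.~Amanov, M.~van den Berg, and J.~Zuiddam.
Multiplying matrices via polynomials: exposition and barriers.
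arXiv:2610.30054, 2026.

\bibitem[AST90]{AST90}
N.~Alon, P.~Seymour, and R.~Thomas.
A separator theorem for nonplanar graphs.
\emph{J. Amer. Math. Soc.}, 3(4), 1990.

\bibitem[AY13]{AY13}
N.~Alon and R.~Yuster.
Matrix sparsification and nested dissection over arbitrary fields.
\emph{J. ACM}, 60(4), 2013.

\bibitem[BGS21]{BGS21}
A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak.
Deterministic decremental SSSP and approximate min-cost flow in almost-linear time.
In \emph{FOCS}, 2021.

\bibitem[BNS19]{BNS19}
J.~van den Brand, D.~Nanongkai, and T.~Saranurak.
Dynamic matrix inverse: improved algorithms and matching conditional lower bounds.
In \emph{FOCS}, 2019.

\bibitem[DEW17]{DEW17}
V.~Dujmovi\'c, D.~Eppstein, and D.~R. Wood.
Structure of graphs with locally restricted crossings.
\emph{SIAM J. Discrete Math.}, 31(2), 2017.

\bibitem[DGG$^+$22]{DGG22}
S.~Dong, Y.~Gao, G.~Goranci, Y.~T. Lee, R.~Peng, S.~Sachdeva, and G.~Ye.
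Nested dissection meets IPMs: planar min-cost flow in nearly-linear time.
In \emph{SODA}, 2022.

\bibitem[DGL$^+$24]{DGL24}
S.~Dong, G.~Goranci, L.~Li, S.~Sachdeva, and G.~Ye.
Fast algorithms for separable linear programs.
In \emph{SODA}, 2024. arXiv:2310.16351.

\bibitem[DR83]{DR83}
I.~S. Duff and J.~K. Reid.
The multifrontal solution of indefinite sparse symmetric linear equations.
\emph{ACM Trans. Math. Software}, 9(3), 1983.

\bibitem[DS07]{DS07}
K.~Diks and P.~Sankowski.
Dynamic plane transitive closure.
In \emph{ESA}, 2007.

\bibitem[DY23]{DY23}
S.~Dong and G.~Ye.
Faster min-cost flow and approximate tree decomposition on bounded treewidth graphs.
arXiv:2308.14727, 2023.

\bibitem[FF09]{FF09}
G.~S. Frandsen and P.~F. Frandsen.
Dynamic matrix rank.
\emph{Theoret. Comput. Sci.}, 410(41), 2009.

\bibitem[FHT20]{FHT20}
M.~F\"urer, C.~Hoppen, and V.~Trevisan.
Efficient diagonalization of symmetric matrices associated with graphs of small treewidth.
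In \emph{ICALP}, 2020.

\bibitem[GHP18]{GHP18}
G.~Goranci, M.~Henzinger, and P.~Peng.
Dynamic effective resistances and approximate Schur complement on separable graphs.
In \emph{ESA}, 2018.

\bibitem[GP13]{GP13}
M.~Gupta and R.~Peng.
Fully dynamic $(1+\epsilon)$-approximate matchings.
In \emph{FOCS}, 2013.

\bibitem[GS22]{GS22}
Y.~Gu and Z.~Song.
A faster small treewidth SDP solver.
arXiv:2211.06033, 2022.

\bibitem[IMH82]{IMH82}
O.~H. Ibarra, S.~Moran, and R.~Hui.
A generalization of the fast LUP matrix decomposition algorithm and applications.
\emph{J. Algorithms}, 3(1), 1982.

\bibitem[Kai80]{Kai80}
T.~Kailath.
\emph{Linear Systems}.
Prentice-Hall, 1980.

\bibitem[KLST01]{KLST01}
M.-Y. Kao, T.-W. Lam, W.-K. Sung, and H.-F. Ting.
A decomposition theorem for maximum weight bipartite matchings.
\emph{SIAM J. Comput.}, 31(1), 2001.

\bibitem[KZ25]{KZ25}
A.~Karczmarz and D.~W. Zheng.
Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more.
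In \emph{SODA}, 2025.

\bibitem[Lov79]{Lov79}
L.~Lov\'asz.
On determinants, matchings, and random algorithms.
In \emph{FCT}, 1979.

\bibitem[LRT79]{LRT79}
R.~J. Lipton, D.~J. Rose, and R.~E. Tarjan.
Generalized nested dissection.
\emph{SIAM J. Numer. Anal.}, 16(2), 1979.

\bibitem[MS06]{MS06}
M.~Mucha and P.~Sankowski.
Maximum matchings in planar graphs via Gaussian elimination.
\emph{Algorithmica}, 45(1), 2006.

\bibitem[MS12]{MS12}
S.~Mozes and C.~Sommer.
Exact distance oracles for planar graphs.
In \emph{SODA}, 2012.

\bibitem[Ope26]{Ope26}
OpenAI.
An upper bound of 9/4 for the matrix multiplication exponent.
Preprint, github.com/openai/math, 2026.

\bibitem[PS16]{PS16}
D.~Peleg and S.~Solomon.
Dynamic $(1+\epsilon)$-approximate matchings: a density-sensitive approach.
In \emph{SODA}, 2016.

\bibitem[San04]{San04}
P.~Sankowski.
Dynamic transitive closure via dynamic matrix inverse.
In \emph{FOCS}, 2004.

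\bibitem[San07]{San07}
P.~Sankowski.
Faster dynamic matchings and vertex connectivity.
In \emph{SODA}, 2007.

\bibitem[Sub93]{Sub93}
S.~Subramanian.
A fully dynamic data structure for reachability in planar digraphs.
In \emph{ESA}, 1993.

\bibitem[Tut48]{Tut48}
W.~T. Tutte.
The dissection of equilateral triangles into equilateral triangles.
\emph{Proc. Cambridge Philos. Soc.}, 44(4), 1948.

\bibitem[Uzn26]{Uzn26}
P.~Uzna\'nski.
Rectangular matrix multiplication from polynomial products.
arXiv:2610.10494, 2026.

\end{thebibliography}
\end{document}
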